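# The Weyl–Berry law for self-similar drums and Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the second term of the eigenvalue counting function of the Laplacian on domains with self-similar boundary of dimension $D\in(d-1,d)$. In the nonlattice case, and for domains bounded by hyperbolic Julia sets, it is a constant times $\lambda^{D/2}$. In the lattice case it is log-periodic, outside at most countably many phases. For the Koch snowflake we obtain the remainder $O(\lambda^{1/2}\log^{3/2}\lambda)$ outside a set of finite measure, and we locate every eigenvalue to the same accuracy. The main tool is a general theorem: when $D>d-1$, two-term asymptotics of the heat trace and of the counting function are equivalent. We also show that one Robin spectrum, with unknown Robin coefficient, determines the Minkowski dimensions of the boundary.

## 1. Introduction

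### 1.1 Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a nonempty bounded open set. Let $H=-\Delta$ with one of the following boundary conditions.

- **Dirichlet.** Here $\Omega$ is arbitrary.
- **Neumann.** Here $\Omega$ is always assumed to be a uniform domain, that is, an $(\varepsilon,\infty)$-domain of Jones [Jo]. Quasidisks are examples.
- **Robin.** Here $\Omega$ is uniform and the form is $\int_\Omega|\nabla u|^2+\int|u|^2d\mu$ on $H^1(\Omega)$. We allow any finite positive measure $\mu$ on $\partial\Omega$ for which restriction of Lipschitz functions extends to a bounded trace $H^1(\Omega)\to L^2(\mu)$.

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues and let $c_d=(2\pi)^{-d}|B(0,1)|$. We use the frequency $k=\sqrt\lambda$ and put
$$
N(k)=\#\{j:\lambda_j\le k^2\},\qquad R(k)=N(k)-c_d|\Omega|k^d,\qquad \Theta(t)=\operatorname{Tr}e^{-tH}-\frac{|\Omega|}{(4\pi t)^{d/2}}.
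$$

### 1.2 Previous work

Berry [Be] conjectured that $R(k)\sim Ak^D$ when $\partial\Omega$ has dimension $D$. Brossard and Carmona [BC] showed that Hausdorff dimension must be replaced by Minkowski dimension, and proved two-sided bounds for the Dirichlet heat trace. Lapidus [La1] proved $R(k)=O(k^D)$.

The modified conjecture, in which $A$ is a universal multiple of the Minkowski content, is true for $d=1$ [LP1] and false for $d\ge2$ [LP2]. The preprint [X], whose full text I have not seen, announces simply connected counterexamples.

This leaves the question of whether the classical fractal domains have a second term at all. Lapidus [La2] conjectured that for self-similar boundaries it is a pure power in the nonlattice case and log-periodic in the lattice case, which includes the Koch snowflake. Second terms have been found for special classes, chiefly unions of scaled copies of a set that are disjoint or joined by narrow openings [FV, LV, MV].

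For the Koch snowflake, log-periodic asymptotics are known for the Dirichlet heat equation [FLV]. For its counting function, the best result known to me is still $O(k^D)$, with explicit constants in [KS]. Snowflakes and Julia sets are studied numerically in [SW]. On Lipschitz domains, Frank and Larson [FL] obtain two-term asymptotics for Riesz means of every positive order, but not for $N$ itself.

On the inverse side, Ammari, Chow and Han [ACH] recover the Minkowski dimensions from Robin ground states of a sequence of prefractals with known Robin coefficients. They ask whether further modes can separate the geometry from an unknown coefficient.

### 1.3 The drums

Take a finite strongly connected directed graph. Assign pairwise disjoint bounded open sets $O_v$ to its vertices. To each edge $e:u\to v$ assign a similarity $S_e$ of ratio $r_e<1$ with $S_eO_v\subset O_u$. Let $K_v$ be the nonempty compact sets satisfying $K_u=\bigcup_{e:u\to v}S_eK_v$.

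We call $\Omega$ a **self-similar drum** if, for some such data:

- **(S1)** the sets $S_eO_v$ are pairwise disjoint, and $K_v\cap O_v\neq\emptyset$ for all $v$;
- **(S2)** $\partial\Omega=\bigcup_vK_v$;
- **(S3)** $S_e(\Omega\cap O_v)=\Omega\cap S_eO_v$ for every edge $e:u\to v$.

Condition (S1) is the strong open set condition, and (S3) says that the similarities respect inside and outside. Each $K_v$ has Hausdorff dimension $D$, where the matrix $(\sum_{e:u\to v}r_e^D)_{u,v}$ has spectral radius one [MW]. The drum is **lattice with period $L$** if the logarithms of the ratios of closed paths generate $L\mathbb Z$. Otherwise it is **nonlattice**.

**Example (snowflakes).** Fix $0<a\le1/3$. Start from a unit equilateral triangle. Repeatedly replace the middle part of each segment, of relative length $a$, by two sides of an outward equilateral triangle. The result is a quasidisk $\Omega_a$.

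Let $O_1,O_2,O_3$ be the open triangles with base angles $\pi/6$ erected outward on the three initial sides. Each of the twelve first-generation segments is a similar image of any initial side. So the graph can be chosen strongly connected, with loops of both ratios $a$ and $(1-a)/2$. Then (S1)–(S3) hold, and $\Omega_a$ is nonlattice exactly when $\log a/\log\frac{1-a}2$ is irrational. This is the case for all but countably many $a$, including $a=1/4$. The Koch snowflake $\Omega_{1/3}$ is lattice with period $\log3$.

A **Julia drum** is the interior $\Omega$ of the filled Julia set of a hyperbolic polynomial $f$ that has connected Julia set $J$ and is not conjugate to a power of $z$. Then $\partial\Omega=J$ is Ahlfors regular of dimension $D\in(1,2)$ [PU, Zd]. For $f=z^2+c$ with $c\ne0$ inside the main cardioid, $\Omega$ is a quasidisk.

### 1.4 Results

We say that $N$ obeys the **periodic law** with period $L$ and profile $p$ if $p$ is bounded, $L$-periodic, right-continuous with left limits, and
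$$
p(s-)\le\liminf_n \frac{R(k_n)}{k_n^{D}}\le\limsup_n \frac{R(k_n)}{k_n^{D}}\le p(s)\tag{1.1}
$$
whenever $k_n\to\infty$ and $\log k_n\to s$ modulo $L$. Thus $R(k)=(p(\log k)+o(1))k^D$ at every phase $s$ except the at most countably many jumps of $p$.

**Theorem A.** *Let $\Omega$ be a self-similar drum with $d-1<D<d$, or a Julia drum.*

1. *If $\Omega$ is nonlattice or is a Julia drum, there is a constant $A$ such that*
$$N(k)=c_d|\Omega|k^d+Ak^D+o(k^D).$$
2. *If $\Omega$ is lattice with period $L$, then $N$ obeys the periodic law with period $L$.*
3. *The constant $A$, respectively the mean of $p$, is negative in the Dirichlet case. It is positive in the Neumann case if $\partial\Omega=\partial\overline\Omega$, as holds for snowflakes and Julia drums. Every Robin problem has the same $A$, respectively $p$, as the Neumann problem.*

**Theorem B.** *Let $\Omega$ be the Koch snowflake, $D=\log4/\log3$, and let $p$ be the profile from Theorem A. Put*
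$$M(k)=\frac{|\Omega|}{4\pi}k^2+p(\log k)\,k^D.$$

1. *In the Dirichlet and Neumann cases, for every $m\ge1$ there is a set $\mathcal E$ with $|\mathcal E\cap[k,\infty)|=O(k^{-m})$ such that*
$$N(k)=M(k)+O(k\log^{3/2}k)\qquad(k\to\infty,\ k\notin\mathcal E).$$
2. *For all three boundary conditions and all $j\ge2$,*
$$\lambda_j=\kappa_j^2+O(j^{1/2}\log^{3/2}j),\qquad \kappa_j=\inf\{k\ge1:M(k)\ge j\}.$$

Both theorems rest on the next one, which assumes neither self-similarity nor any condition on billiard trajectories. Write $\rho(x)=\operatorname{dist}(x,\partial\Omega)$.

**Theorem C.** *Suppose that $d-1<D<d$ and*
$$|\{x\in\Omega:\rho(x)<r\}|\le Cr^{d-D}\qquad(r>0).\tag{1.2}$$
*Put $Y(s)=e^{-Ds}\Theta(e^{-2s})$.*

1. *$R(k)/k^D\to A$ as $k\to\infty$ if and only if $Y(s)\to\Gamma(1+D/2)A$ as $s\to\infty$.*
2. *$N$ obeys a periodic law with period $L$ if and only if $q(s)=\lim_nY(s+nL)$ exists for every $s$. In that case $q$ determines $p$, and the mean of $q$ is $\Gamma(1+D/2)$ times the mean of $p$.*

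We say that $\Omega$ has **two-sided corkscrews** if, for some $c>0$, all $z\in\partial\Omega$ and all $r\le1$, both $B(z,r)\cap\Omega$ and $B(z,r)\setminus\Omega$ contain a ball of radius $cr$. Every quasidisk has this property. Let $\mathcal N(r)$ be the least number of $r$-balls covering $\partial\Omega$.

**Theorem D.** *If $\Omega$ has two-sided corkscrews, then for small $t$*
$$-\Theta(t)\asymp\mathcal N(\sqrt t)\quad\text{(Dirichlet)},\qquad \Theta(t)\asymp\mathcal N(\sqrt t)\quad\text{(Neumann, Robin)}.$$

The Dirichlet case is essentially in [BC]. The spectrum determines $|\Omega|$, hence $\Theta$. By Theorem D, the lower and upper Minkowski dimensions of $\partial\Omega$ are the lower and upper limits of $2\log|\Theta(t)|/\log(1/t)$. No knowledge of $\mu$ is needed. This answers the question of [ACH] for the dimension, when the whole spectrum of the fractal domain is available.

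**What is not proved.** For the Koch snowflake I do not decide whether $p$ is continuous, nonconstant, or of one sign. In particular, I do not remove the exceptional set in Theorem B(1). Jumps do occur for some lattice drums: the union of the holes of the Sierpiński carpet has Dirichlet eigenvalues of multiplicity $\gtrsim k^D$.

## 2. Preliminaries

Let $u_j$ be real orthonormal eigenfunctions and put $N(x,k)=\sum_{\lambda_j\le k^2}u_j(x)^2$. Let $G(t,x,y)$ be the heat kernel of $H$, and $g_t$ the heat kernel of $\mathbb R^d$.

In the Dirichlet and Neumann cases we also use localized operators. Let $W\subset\mathbb R^d$ be open and let $w$ be a weight with $\frac12\le w\le2$. Take the functions in the form domain of $H$ that vanish outside a compact subset of $W$. On their closure, the form $\int|\nabla u|^2$ defines an operator $H_W^w$ in $L^2(\Omega\cap W,w\,dx)$. Its heat kernel with respect to $w\,dx$ is $G_W^w$. We omit $w$ if $w=1$, and $W$ if $W=\mathbb R^d$.

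For a given boundary condition, *$H_W^w$ depends only on $W$, $\Omega\cap W$ and $w|_W$.*

All our forms are Dirichlet forms satisfying Nash's inequality $\|u\|_2^{2+4/d}\le C\|u\|_{H^1}^2\|u\|_1^{4/d}$. Hence $\|e^{-tH}\|_{1\to\infty}\le Ct^{-d/2}$ for $t\le1$ [Da, §2.4], and consequently
$$
\langle u,\mathbf 1_{[0,k^2]}(H)u\rangle\le Ck^d\|u\|_1^2,\qquad N(x,k)\le Ck^d\qquad(k\ge1).\tag{2.1}
$$
The same bounds hold uniformly for all $H^w_W$.

**Lemma 2.1 (locality).**

(i) *If $W,W'$ are open and $\operatorname{dist}(X,W^c)\ge r$, then, with the semigroups extended by zero,*
$$\|(e^{-tH_{W'}}-e^{-tH_{W'\cap W}})\mathbf 1_X\|\le2e^{-r^2/4t}.$$

(ii) *If $x\in\Omega$, $B(x,r)\subset W$, $w$ is smooth near $x$ and $t\le1$, then for every $m\ge 0$*
$$|G^w(t,x,x)-G^w_W(t,x,x)|\le C_mt^{-d/2}(\sqrt t/r)^m.$$

*Proof.* The form domains are stable under multiplication by bounded Lipschitz functions. So waves propagate with speed at most $\sup w^{-1/2}$ [Si]. As long as a finite-energy wave has compact support in $W$, it also solves the localized wave equation. By uniqueness the two waves agree during that time. Now use
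$$e^{-tH}=(4\pi t)^{-1/2}\int_{\mathbb R} e^{-s^2/4t}\cos(s\sqrt H)\,ds.$$
In (i) only $|s|\ge r$ contributes to the difference, which gives the bound.

In (ii) we may assume $\sqrt t\le r$. For $u$ supported in $B(x,r/2)$, the two waves agree when $|s|\le r/4$. So in the difference we may insert a factor $1-\chi(s/r)$, where $\chi\in C_c^\infty(-\frac14,\frac14)$ is even and equals $1$ near $0$. This replaces $e^{-tH}$ by $\varphi(\sqrt{tH})$, and integration by parts gives
$$|\varphi(y)|\le C_m(\sqrt t/r)^m(1+y)^{-d-1}.$$
By (2.1), $|\langle u,\varphi(\sqrt{tH})u\rangle|\le C_m(\sqrt t/r)^mt^{-d/2}\|u\|_1^2$ for both operators. Let $u$ tend to a point mass at $x$, where the heat kernels are continuous. ∎

For the Dirichlet and Neumann problems, put
$$h(x,k)=k^{-d}G(k^{-2},x,x)-(4\pi)^{-d/2}\quad(x\in\Omega),\qquad h(x,k)=0\quad(x\notin\Omega).$$
Then $\Theta(k^{-2})=k^d\int h(x,k)\,dx$. For a similarity $S$ of ratio $r$ we have $h_{S\Omega}(Sx,k)=h_\Omega(x,rk)$. Applying Lemma 2.1(ii) to both $\Omega$ and $\mathbb R^d$, with $W=B(x,\rho(x))$, gives
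$$|h(x,k)|\le C_m(1+k\rho(x))^{-m}\qquad(k\ge1).\tag{2.2}$$

**Lemma 2.2 (Robin versus Neumann).** *With superscripts $\mathrm R$ and $\mathrm N$ for the two problems, $\lambda^{\mathrm R}_j\ge\lambda^{\mathrm N}_j$. For $k\ge1$ and $t\le1$,*
$$\sum_{\lambda_j^{\mathrm N}\le k^2}(\lambda_j^{\mathrm R}-\lambda_j^{\mathrm N})\le C\mu(\partial\Omega)k^d,\qquad 0\le\Theta^{\mathrm N}(t)-\Theta^{\mathrm R}(t)\le C\mu(\partial\Omega)t^{1-d/2}.$$

*Proof.* The ordering follows from min–max. Let $u_j$ be the Neumann eigenfunctions and $b_j=\int u_j^2\,d\mu$. Truncating Lipschitz approximations shows that the trace does not increase the $L^\infty$ norm. Apply this to rational linear combinations of the $u_j$. Then (2.1) gives $\sum_{\lambda_j^{\mathrm N}\le k^2}u_j^2\le Ck^d$ $\mu$-almost everywhere, so
$$\sum_{\lambda_j^{\mathrm N}\le k^2}b_j\le C\mu(\partial\Omega)k^d.$$
The variational principle for sums of eigenvalues now gives the first estimate. By Jensen's inequality, $\langle u_j,e^{-tH^{\mathrm R}}u_j\rangle\ge e^{-t\lambda_j^{\mathrm N}}(1-tb_j)$. Summing over $j$ gives the second. ∎

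## 3. From the heat trace to the counting function

The remainder $R$ is not monotone, and it can jump upward by an amount of order $k^D$. The key observation is that it cannot fall quickly. Put $\theta=D-d+1\in(0,1)$.

**Proposition 3.1.** *Under (1.2), for $1\le k\le k'\le2k$,*
$$|R(k)|\le Ck^D,\qquad R(k')-R(k)\ge-Ck^{d-1}(k'-k)^\theta.\tag{3.1}$$

*Proof.* Let $R(x,k)=N(x,k)-c_dk^d$. As in [FL], we use the pointwise Weyl law
$$|R(x,k)|\le Ck^{d-1}/\rho(x)\qquad\text{if }k\rho(x)\ge1.\tag{3.2}$$
This follows from [Sa, Corollary 3.1]. Its proof uses only finite propagation speed inside $\Omega$, so it applies to all three boundary conditions. Together with (2.1) it gives
$$|R(x,k)|\le Ck^{d-1}\min\{k,1/\rho(x)\}.\tag{3.3}$$

Since $N(x,\cdot)$ is nondecreasing, $R(x,k')-R(x,k)\ge-Ck^{d-1}(k'-k)$. If $1/\rho(x)<k'-k$, we may instead apply (3.2) at both $k$ and $k'$. Therefore
$$R(x,k')-R(x,k)\ge-Ck^{d-1}\min\{k'-k,1/\rho(x)\}.$$
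Finally, for every $a>0$,
$$\int_\Omega\min\{a,1/\rho\}\,dx=\int_0^a|\{x\in\Omega:\rho(x)<1/s\}|\,ds\le C\int_0^as^{D-d}\,ds=\frac C\theta a^\theta.$$
The last integral converges because $D>d-1$. Take $a=k$ and $a=k'-k$. ∎

### Proof of Theorem C

With (3.1) available, the argument is of the classical Wiener–Pitt type [Ko, Chapter II]. Let $Q(s)=e^{-Ds}R(e^s)$ for $s\ge0$, and $Q(s)=0$ for $s<0$. By (3.1), $Q$ is bounded and
$$Q(s')-Q(s)\ge-C(s'-s)^\theta\qquad(0\le s\le s'\le s+\log2).\tag{3.4}$$
From $\Theta(t)=\int_0^\infty2tke^{-tk^2}R(k)\,dk$ we obtain, as $s\to\infty$,
$$Y(s)=\int\psi(u)Q(s+u)\,du+o(1),\qquad\psi(u)=2e^{(2+D)u}\exp(-e^{2u}).\tag{3.5}$$
Moreover,
$$\int\psi(u)e^{i\tau u}\,du=\Gamma\Big(1+\frac{D+i\tau}2\Big)\ne0\qquad(\tau\in\mathbb R).$$
Both "only if" statements follow from (3.5) by dominated convergence.

Suppose now that $q$ exists. By Wiener's theorem, the translates of $\psi$ span a dense subspace of $L^1(\mathbb R)$. By (3.5), the bounded sequence $Q(\cdot+nL)$ therefore converges weak-* to some $P\in L^\infty$. This $P$ is $L$-periodic, and it is the unique bounded solution of
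$$\int\psi(u)P(s+u)\,du=q(s).$$
This gives the relation between the means. It also shows that $P$ is constant when $q$ is.

Average (3.4) over small simultaneous translations of $s$ and $s'$, and pass to the limit. It follows that $P$ satisfies (3.4) at its Lebesgue points. Hence $P$ has left and right limits at every point, taken along Lebesgue points. Indeed, (3.4) bounds the upper limit on either side by the lower limit on that side.

Let $p(s)$ be the right limit. Then $p=P$ almost everywhere, $p$ is right-continuous with left limits, and $p$ satisfies (3.4).

For small $\delta>0$ and large $s$, (3.4) gives
$$\frac1\delta\int_{s-\delta}^sQ-C\delta^\theta\le Q(s)\le\frac1\delta\int_s^{s+\delta}Q+C\delta^\theta.$$
Put $s=\log k_n$, let $n\to\infty$ using weak-* convergence, and then let $\delta\to0$. This proves (1.1). Part 1 is the case of constant $q$. ∎

## 4. Size and sign of the boundary term

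The next inequality refines Kröger's plane-wave argument [Kr] by keeping the convexity remainder.

**Proposition 4.1.** *In the Neumann case there is $c=c(d)>0$ such that, for all $t>0$,*
$$\Theta(t)\ge c\,t^{-d/2}\int_\Omega\int_{\Omega^c}g_t(x-y)\,dy\,dx.$$

*Proof.* By scaling, take $t=1$. Let $\mathrm e_\xi(x)=e^{i\xi\cdot x}$, $b=|\xi|^2$ and $m_j(\xi)=|\langle u_j,\mathrm e_\xi\rangle|^2$. Then
$$\sum_jm_j=|\Omega|,\qquad\sum_j\lambda_jm_j=b|\Omega|,\qquad\int m_j\,d\xi=(2\pi)^d.$$
Consequently
$$\Theta(1)=(2\pi)^{-d}\int\sum_j\big[e^{-\lambda_j}-e^{-b}+e^{-b}(\lambda_j-b)\big]m_j(\xi)\,d\xi.$$
The bracket is nonnegative. For $b\le1$ it is at least $c(\lambda_j-b)^2/(1+\lambda_j)$, because $e^{-y}-1+y\ge cy^2/(2+y)$ for $y\ge-1$.

For $v\in H^1(\Omega)$, the Cauchy–Schwarz inequality in the eigenbasis gives
$$\Big|\int_\Omega(\nabla\mathrm e_\xi\cdot\nabla\bar v-b\,\mathrm e_\xi\bar v)\Big|^2\le\|v\|_{H^1(\Omega)}^2\sum_j\frac{(\lambda_j-b)^2}{1+\lambda_j}m_j(\xi).$$
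Take $v=\mathrm e_\xi\phi$ with real $\phi\in H^1(\mathbb R^d)$. The integral on the left equals $i\int_\Omega\xi\cdot\nabla\phi$. For $b\le1$ we have $\|v\|^2_{H^1(\Omega)}\le2\|\phi\|^2_{H^1(\mathbb R^d)}$. Taking the supremum over $\phi$ shows that the last sum is at least $\frac12\|\xi\cdot\nabla\mathbf 1_\Omega\|^2_{H^{-1}(\mathbb R^d)}$.

Integrating over $|\xi|\le1$ yields
$$\Theta(1)\ge c\int\frac{|\eta|^2}{1+|\eta|^2}|\widehat{\mathbf 1_\Omega}(\eta)|^2d\eta\ge c'\int(1-e^{-|\eta|^2})|\widehat{\mathbf 1_\Omega}(\eta)|^2d\eta.$$
By Plancherel's theorem, the last integral is $(2\pi)^d\int_\Omega\int_{\Omega^c}g_1(x-y)\,dy\,dx$. ∎

### Proof of Theorem D

For $i\ge0$ we have $|\{\rho<2^i\sqrt t\}|\le C2^{id}t^{d/2}\mathcal N(\sqrt t)$. So (2.2) gives $|\Theta(t)|\le C\mathcal N(\sqrt t)$ in the Dirichlet and Neumann cases.

In the Dirichlet case,
$$G(t,x,x)=\int_\Omega G(t/2,x,y)^2dy\le(4\pi t)^{-d/2}-\int_{\Omega^c}g_{t/2}(x-y)^2dy.$$
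By this and Proposition 4.1, both $-\Theta$ (Dirichlet) and $\Theta$ (Neumann) are at least
$$c\,t^{-d}\,\big|\{(x,y)\in\Omega\times\Omega^c:|x-y|\le2\sqrt t\}\big|.$$
There are $c\mathcal N(\sqrt t)$ disjoint balls of radius $\sqrt t$ centred on $\partial\Omega$. Each contributes at least $ct^d$ to this measure, by the corkscrew condition.

Finally, $\mathcal N(r)\ge cr^{1-d}$, because $\partial\Omega$ projects onto a set with interior in a hyperplane. Hence the Robin correction in Lemma 2.2 is $o(\mathcal N(\sqrt t))$. ∎

## 5. Proof of Theorem A

By Lemma 2.2, the Robin and Neumann functions $Y$ differ by $o(1)$. In view of Theorem C, it suffices to treat the Dirichlet and Neumann heat traces. The use of renewal theory follows [Lal, FLV, LV].

### 5.1 A renewal criterion

Let $U_1\subset U$ be bounded open sets and let $f:U_1\to U$ be locally conformal, with local scale factor $|f'|$. Assume that $|(f^n)'|\ge c\Lambda^n$, with $\Lambda>1$, wherever $f^n$ is defined.

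Fix a continuous $\chi$ with $\chi=0$ on $(0,1]$ and $\chi=1$ on $[2,\infty)$, and put $\tilde h(x,k)=\chi(k)h(x,k)$. For $x,y\in U$ define
$$F(x,k)=\tilde h(x,k)-\mathbf 1_{U_1}(x)\,\tilde h\Big(fx,\frac k{|f'(x)|}\Big),\qquad \nu_y=\sum_{n\ge0}\sum_{f^nx=y}|(f^n)'(x)|^{-D}\,\delta_{\log|(f^n)'(x)|}.$$

**Lemma 5.1.** *Suppose that $\sup_{y,s}\nu_y([s,s+1])<\infty$ and that, for some $\gamma>0$ and all large $k$,*
$$\int_{\mathbb R^d\setminus U}|h(x,k)|\,dx+\int_U\sup_{k\le k'\le3k}|F(x,k')|\,dx\le Ck^{D-d-\gamma}.\tag{5.1}$$
*If $s_i\to\infty$ and $\nu_y(s_i+\cdot)$ converges vaguely for every $y$, then $Y(s_i)$ converges.*

*Proof.* Telescoping gives
$$\tilde h(x,k)=\sum_nF\big(f^nx,\ k/|(f^n)'(x)|\big),$$
summed over those $n\ge0$ for which $f^nx$ is defined. The sum is finite because $f$ is expanding.

Put $k=e^s$ and $\phi_y(s)=e^{(d-D)s}F(y,e^s)$. Integrate over $U$ and substitute $y=f^nx$ in each term. Using (5.1) outside $U$, we get
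$$Y(s)=\int_U\int\phi_y(s-\sigma)\,d\nu_y(\sigma)\,dy+o(1).$$
Each $\phi_y$ is continuous and vanishes on a fixed left half-line. Since $F$ is bounded, (5.1) shows that
$$\Phi(y)=\sum_{j\in\mathbb Z}\sup_{[j,j+1]}|\phi_y|$$
is integrable over $U$. The inner integral is bounded by $C\Phi(y)$, and it converges along $s_i$ whenever $\Phi(y)<\infty$. Dominated convergence finishes the proof. ∎

### 5.2 Self-similar drums

Let $U=\bigcup O_v$ and $U_1=\bigcup S_eO_v$, and let $f=S_e^{-1}$ on $S_eO_v$. For a path $\omega=e_1\cdots e_n$ ending at $v$, write $S_\omega=S_{e_1}\cdots S_{e_n}$. Let $r_\omega$ be its ratio, and put $K_\omega=S_\omega K_v$ and $O_\omega=S_\omega O_v$. Let $r_*=\min r_e$.

Let $(\alpha_v)$ be a positive right eigenvector of the matrix defining $D$. Give the edge $e:u\to v$ the transition probability $r_e^D\alpha_v/\alpha_u$. A path $\omega$ from $u$ to $v$ then has probability $r_\omega^D\alpha_v/\alpha_u$.

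For $r<1$ let $\mathcal P_r$ be the set of paths, from all starting vertices, stopped when first $r_\omega\le r$. Each has probability $\asymp r^D$, so $\#\mathcal P_r\asymp r^{-D}$. The sets $K_\omega$, $\omega\in\mathcal P_r$, cover $\partial\Omega$, which proves (1.2). The corresponding sets $O_\omega$ are disjoint.

**The measures $\nu_y$.** For $y\in O_v$ we have $\nu_y=\sum r_\omega^D\delta_{\log(1/r_\omega)}$, summed over paths ending at $v$. Let the edge $e$ take time $\log(1/r_e)$. Then $\nu_y$ is a finite linear combination of renewal measures of delayed renewal processes, namely the visits of the Markov chain to $v$.

The return time has finite mean, and its values generate the same group as the closed paths. So the $\nu_y$ are uniformly bounded on unit intervals. By Blackwell's renewal theorem [Fe, §XI.1], $\nu_y(s+\cdot)$ converges vaguely as $s\to\infty$ in the nonlattice case. In the lattice case it converges along each progression $s_0+nL$.

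**The junctions are negligible.** Put $E_r=\{x:\rho(x)<r,\ B(x,r)\not\subset U_1\}$. We claim that, for some $\gamma_0>0$ and all small $r$,
$$|E_r|\le Cr^{d-D+\gamma_0}.\tag{5.2}$$

By (S1), there are paths $\pi_v$ starting at $v$, of a common length $\ell$, with $\operatorname{dist}(K_{\pi_v},O_v^c)\ge c_0$ for some $c_0\in(0,1]$. Let $n$ be the largest integer with $c_0r_*^{(n+1)\ell}\ge2r$. Split the first $(n+1)\ell$ edges of $\omega\in\mathcal P_r$ into blocks of length $\ell$.

Suppose that a block other than the first is one of the $\pi_v$, and let $\omega'$ be the part of $\omega$ before it. Then the $2r$-neighbourhood of $K_\omega$ lies in $O_{\omega'}\subset U_1$. So no point within distance $r$ of $K_\omega$ belongs to $E_r$.

The remaining paths have total probability at most $C(1-c)^n\le Cr^{\gamma_0}$. There are thus at most $Cr^{\gamma_0-D}$ of them, and the $r$-neighbourhoods of their sets $K_\omega$ cover $E_r$. This proves (5.2).

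**Proof of (5.1).** Let $r=k^{\epsilon-1}$ with $\epsilon>0$ small, and let $k\le k'\le3k$. Discard the points $x$ with $x\in E_r$ or $fx\in E_{r/r_*}$. By (5.2) they have measure $O(k^{D-d-\gamma})$ for some $\gamma>0$, and the integrands are bounded. At every other point the integrands are $O(k^{-m})$ for all $m$:

- Suppose $B(x,r)\subset U_1$. Then the ball lies in a single $S_eO_v$, where $\Omega$ and $S_e\Omega$ coincide by (S3). Lemma 2.1(ii) and scaling give $F(x,k')=O(k^{-m})$.
- Suppose $B(x,r)\not\subset U_1$. Then $\rho(x)\ge r$, so $h(x,k')=O(k^{-m})$ by (2.2). If $x\in S_eO_v$, then $B(fx,r/r_e)$ is not contained in $O_v$, hence not in $U$. So $\rho(fx)\ge r/r_*$, and (2.2) also bounds the second term of $F$.

Lemma 5.1 and Theorem C now prove parts 1 and 2 for self-similar drums.

**Signs.** Consider the Dirichlet case. Let $G^{(v)}$ be the Dirichlet heat kernel of $\mathbb R^d\setminus K_v$, and put
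$$\beta_v(\tau)=\int_{\Omega\cap O_v}\big(g_\tau(0)-G^{(v)}(\tau,x,x)\big)\,dx.$$
The set $K_v$ is nonpolar because $D>d-2$, and $\Omega\cap O_v\neq\emptyset$. So $\beta_v$ is continuous and strictly positive.

For $\omega\in\mathcal P_{\sqrt t}$ ending at $v$, domain monotonicity and scaling show that $\Omega\cap O_\omega$ contributes at least $\beta_v(t/r_\omega^2)\ge c$ to $-\Theta(t)$. All other contributions are nonnegative. Hence $\limsup Y<0$.

If $\partial\Omega=\partial\overline\Omega$, each $O_v$ contains a ball inside $\Omega$ and a ball outside $\Omega$. Their images under the $S_\omega$ are two-sided corkscrews. Theorem D then gives $\liminf Y>0$ in the Neumann case. With Theorem C this proves part 3.

### 5.3 Julia drums

We use standard facts about hyperbolic maps [PU]. Let $U$ be a thin neighbourhood of $J$ in a metric in which $f$ expands, and let $U_1=f^{-1}U\subset U$. Then $f^{-1}\Omega=\Omega$ and $\rho(fx)\asymp\rho(x)$ on $U_1$. On $f^{-n}U$ we have $|(f^n)'|\ge c\Lambda^n$ and $\rho\le C\Lambda^{-n}$.

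All inverse branches of the iterates are univalent on discs of a fixed radius centred on $J$. Ahlfors regularity of $J$ gives (1.2). Both $\Omega$ and the basin of infinity have boundary $J$, so compactness gives two-sided corkscrews at any fixed scale. Koebe's distortion theorem transports them to all smaller scales. Hence the signs in part 3 follow from Theorem D.

**The measures $\nu_y$.** Let
$$n_y(T)=\#\{(n,x):f^nx=y,\ |(f^n)'(x)|\le T\}.$$
By [OW], the number of primitive periodic orbits in $J$ with multiplier of modulus less than $T$ is asymptotic to $\operatorname{Li}(T^D)$. So the logarithms of these moduli do not lie in a discrete group, that is, $\log|f'|$ is nonlattice.

Lalley's renewal theorem [Lal, Theorem 1], applied to a Markov coding of $f|_J$, then gives $n_\xi(T)\sim c(\xi)T^D$ uniformly in $\xi\in J$, with $c(\xi)\asymp1$.

For $y\in U$, let $\xi$ be a nearest point of $J$. By Koebe's theorem,
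$$n_\xi(Te^{-C\rho(y)})\le n_y(T)\le n_\xi(Te^{C\rho(y)}).$$
In particular, $n_y(T)\le CT^D$. Apply these inequalities to each term of
$$n_y(T)=O_m(1)+\sum_{f^my'=y}n_{y'}\big(T/|(f^m)'(y')|\big).$$
It follows that the upper and lower limits of $T^{-D}n_y(T)$ differ by a factor of at most $\exp(C\Lambda^{-m})$. Letting $m\to\infty$ shows that the limit exists.

Hence the $\nu_y$ are uniformly bounded on unit intervals, and $\nu_y(s+\cdot)$ tends vaguely to a multiple of Lebesgue measure.

**Lemma 5.2.** *For $x\in U_1$ and large $k$, $|F(x,k)|\le Ck^{-1/2}$.*

*Proof.* We may assume $x\in\Omega$. Put $a=|f'(x)|$, $\phi=f/a$, $t=k^{-2}$ and $B=B(x,k^{-1/2})$. The map $\phi$ is univalent on $B$ and takes $B\cap\Omega$ onto $\phi(B)\cap a^{-1}\Omega$. Also $\phi(B)\supset B(\phi(x),k^{-1/2}/4)$.

Let $w=|\phi'|^2$ on $B$ and $w=1$ elsewhere. Then $b=w-1$ satisfies $\|b\|_\infty\le Ck^{-1/2}$. The Dirichlet integral is conformally invariant, so composition with $\phi$ identifies the operator of $a^{-1}\Omega$ localized to $\phi(B)$ with $H_B^w$. By Lemma 2.1(ii), applied twice, it remains to prove
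$$|G^w(t,x,x)-G(t,x,x)|\le C\|b\|_\infty/t.\tag{5.3}$$

Use the Cauchy formula for the semigroups on the contour $z=-1/t+\sigma e^{\pm i\pi/4}$, $\sigma\ge0$. The kernel of $(H^w-z)^{-1}$ with respect to $w\,dx$ is the kernel of $(H-zw)^{-1}$ with respect to $dx$. With $T_z=(H-z)^{-1}$,
$$(H-zw)^{-1}-T_z=T_z\,zb\,(1-T_zzb)^{-1}\,T_z.$$
On the contour, $|\lambda-z|\ge c(\lambda+|z|)$ for $\lambda\ge0$. Hence $\|zT_z\|_{2\to2}\le C$. By (2.1) with $d=2$,
$$\|T_z\|_{1\to2}^2=\|T_z\|_{2\to\infty}^2=\sup_y\sum_j\frac{u_j(y)^2}{|\lambda_j-z|^2}\le\frac C{|z|}.$$
So the resolvent difference has $L^1\to L^\infty$ norm at most $C\|b\|_\infty$. Since $\int|e^{-tz}|\,|dz|\le C/t$, this proves (5.3). ∎

The integrands in (5.1) are $O(k^{-m})$ where $\rho\ge k^{\epsilon-1}$, by (2.2). The remaining set lies in $U_1$ and has measure $O(k^{(\epsilon-1)(2-D)})$. On it we apply Lemma 5.2. This gives (5.1) for small $\epsilon$. Lemma 5.1 and Theorem C complete the proof of Theorem A. ∎

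## 6. The Koch snowflake

We first show that a straight cut changes the counting function very little, even though it meets the fractal boundary. Estimating such changes through singular values of a semigroup difference is an idea used in [HKNSV].

**Lemma 6.1.** *Let $d=2$, let $H$ be a Dirichlet or Neumann Laplacian, and let $\Sigma$ be a finite union of closed segments. Let $N^\Sigma$ be the counting function of $H_{\Sigma^c}$. For every $m\ge1$ and all large $k$,*
$$N^\Sigma(k)\le N(k)\le N^\Sigma(k+k^{-m})+C_mk\log^{3/2}k.$$

*Proof.* The first inequality follows from min–max. For the second, put
$$t=k^{-2},\qquad r=2k^{-1}\sqrt{(m+2)\log k},\qquad\eta=e^{-r^2/4t}=k^{-m-2}.$$
Let $X$ and $W$ be the open $r$- and $2r$-neighbourhoods of $\Sigma$. Apply Lemma 2.1(i) once on $X^c$ and twice on $X$. This gives
$$\big\|e^{-tH}-e^{-tH_{\Sigma^c}}-(e^{-tH_W}-e^{-tH_{W\setminus\Sigma}})\mathbf 1_X\big\|\le6\eta.$$
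By (2.1), each of $H_W$ and $H_{W\setminus\Sigma}$ has at most
$$C|W|(r/2t)^2\le C_mk\log^{3/2}k$$
eigenvalues below $(r/2t)^2$. On the rest of the spectrum their semigroups have norm at most $\eta$.

Thus $e^{-tH}-e^{-tH_{\Sigma^c}}$ is within $8\eta$ of an operator of rank $n\le 2C_mk\log^{3/2}k$. If $j>n$ and $\lambda_j\le k^2$, Weyl's inequality for singular values gives
$$\exp\big(-t\lambda_{j-n}(H_{\Sigma^c})\big)\ge e^{-1}-8\eta.$$
Hence $\lambda_{j-n}(H_{\Sigma^c})\le k^2(1+C\eta)\le(k+k^{-m})^2$. ∎

### Proof of Theorem B(1)

Let $T$ be the initial open triangle, so that $|\Omega|=\frac85|T|$. Let $N_O$ be the counting function of $H_{O_1}$. By (3.3), the Dirichlet counting function of a triangle equals its Weyl term up to $O(k\log k)$.

Cut $\Omega$ along the boundaries of $T,O_1,O_2,O_3$. The cut operator is the direct sum of the Dirichlet Laplacian on $T$ and three copies of $H_{O_1}$.

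Cut $3\Omega$ in the same way at the next generation. This gives the Dirichlet Laplacians on $3T$ and on three copies of $T$, together with twelve copies of $H_{O_1}$.

Let $\mathcal E_0$ be the set of $k\ge2$ with $N_O(k+k^{-m-2})\ne N_O(k)$. Since $N_O(k)\le Ck^2$, we have $|\mathcal E_0\cap[k,\infty)|\le Ck^{-m}$. For large $k\notin\mathcal E_0$, Lemma 6.1 gives
$$N(k)=3N_O(k)+\frac{|T|}{4\pi}k^2+O(k\log^{3/2}k),$$
$$N(3k)=12N_O(k)+\frac{12|T|}{4\pi}k^2+O(k\log^{3/2}k).$$
Since $8|T|=5|\Omega|$, it follows that
$$R(3k)-4R(k)=O(k\log^{3/2}k).\tag{6.1}$$

Let $\mathcal E$ be the union of $\bigcup_{n\ge0}3^{-n}\mathcal E_0$ and the countable set of $k$ for which $p$ jumps at $\log k$. Then $|\mathcal E\cap[k,\infty)|\le Ck^{-m}$.

For $k\notin\mathcal E$, Theorem A and $3^D=4$ give $4^{-n}R(3^nk)\to p(\log k)k^D$. Summing (6.1) along $3^nk$,
$$|R(k)-p(\log k)k^D|\le C\sum_{n\ge0}(3/4)^nk\log^{3/2}(3^nk)\le C'k\log^{3/2}k.\qquad∎$$

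### Proof of Theorem B(2)

Since $p$ is bounded and satisfies (3.4), the function $p(\log k)k^D$ satisfies (3.1). Because $\theta<1$, there are $c,C_0>0$ such that
$$M(k+\ell)-M(k)\ge ck\ell,\qquad N(k+\ell)-N(k)\ge ck\ell\qquad(C_0\le\ell\le k).\tag{6.2}$$

Consider first the Dirichlet and Neumann cases, with $j$ large. Then $\kappa_j\asymp\sqrt j$ and $M(\kappa_j-1)<j\le M(\kappa_j)$. Put $\ell=C_1\log^{3/2}j$. Choose $k_\pm\notin\mathcal E$ with
$$k_+\in[\kappa_j+\ell,\ \kappa_j+\ell+1],\qquad k_-\in[\kappa_j-\ell-2,\ \kappa_j-\ell-1].$$
If $C_1$ is large, part 1 and (6.2) give $N(k_-)<j\le N(k_+)$. Hence $|\sqrt{\lambda_j}-\kappa_j|\le\ell+2$, which is the claim.

For the Robin case, put $k=(\lambda_j^{\mathrm N})^{1/2}$. Suppose that $\lambda_j^{\mathrm R}\ge(k+2\ell)^2$ for some $\ell\in[C_0,k]$. By (6.2), at least $ck\ell$ indices $i>j$ satisfy $\lambda_i^{\mathrm N}\le(k+\ell)^2$. Each of them has $\lambda_i^{\mathrm R}-\lambda_i^{\mathrm N}\ge2k\ell$.

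Lemma 2.2 now gives $k^2\ell^2\le Ck^2$, so $\ell$ is bounded. Therefore $\lambda_j^{\mathrm R}-\lambda_j^{\mathrm N}=O(\sqrt j)$, and the Robin case follows from the Neumann case. ∎
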